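\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, tikz-cd, hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HZ}{H\underline{\mathbb{Z}}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\bQ}{\bar{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\nv}{\mathfrak{v}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\title[The $\bar\kappa$-family and the New Doomsday Conjecture]{The $\bar{\kappa}$-Family and the New Doomsday Conjecture on the Adams 4-Line}
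\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Minami's New Doomsday Conjecture on the 4-line of the mod 2 Adams spectral sequence: once $t$ is divisible by a fixed power of 2, no nonzero class in $\Ext^{4,t}$ is a permanent cycle. In particular, the $\bar\kappa$-family, which Li, Shi, Wang, and Xu detected in Real bordism, is finite. In the proof, we combine the Hill--Hopkins--Ravenel gap with descent along a norm of Real bordism, and we detect the classes in the cohomology of a stack of formal modules.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}

In 1960, Adams \cite{Adams} showed that only finitely many of the classes $h_j$ survive the mod 2 Adams spectral sequence. The corresponding statement for their squares took another fifty years.

\begin{thm}[Hill--Hopkins--Ravenel \cite{HHR}]
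For $j \geq 7$, the class $h_j^2$ is not a permanent cycle.
\end{thm}

Both families are orbits of the operation $\Sq^0$ on $\Ext_{\mathcal{A}_*}(\F,\F)$, which preserves the filtration and doubles the internal degree. Minami \cite{Minami} predicted that all orbits behave in this way.

\begin{conj}[New Doomsday Conjecture]
Every $\Sq^0$-family has only finitely many members that are nonzero on the $E_\infty$-page.
\end{conj}

Li, Shi, Wang, and Xu \cite{LSWX} singled out a third family,
$$g_k \in \Ext_{\mathcal{A}_*}^{4,\,3\cdot 2^{k+2}}(\F,\F), \qquad k \geq 1,$$
and named its surviving members the \emph{$\bar\kappa$-family}. They proved that the fixed points of Real bordism detect this family, together with the Hopf and Kervaire classes. The classes $g_1$ and $g_2$ survive and $g_3$ does not \cite{IWX}. They asked about the remaining $g_k$, and suggested that the norms $MU^{((G))} = N_{C_2}^G MU_\mathbb{R}$ for large groups $G$ might rule them out when $k$ is large. We use these norms to rule out the $g_k$, along with every other $\Sq^0$-family on the 4-line.

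\begin{thm}[Theorem~\ref{thm:main}, New Doomsday Conjecture on the 4-line]\label{INTROthm:main}
There is an integer $j_0$ such that, whenever $2^{j_0}$ divides $t$, every nonzero element of $\Ext^{4,t}_{\mathcal{A}_*}(\F,\F)$ supports a nonzero Adams differential.
\end{thm}

\begin{cor}\label{INTROcor:kappa}
Only finitely many of the classes $g_k$ are permanent cycles. Hence the $\bar\kappa$-family is finite.
\end{cor}

One bound $j_0$ serves all families at once. For example, no nonzero product $h_i^2h_j^2$ with $i,j \geq j_0$ survives, however far apart $i$ and $j$ are. Our proof gives no numerical value for $j_0$, so it does not decide the fate of $g_4$. We make no claim about the other lines.

Here is what was known above the 2-line. Bruner's power operations \cite{BMMS} give $d_2(\Sq^0x) = h_0\Sq^1x$ in even internal degrees. This produces differentials on several families of the 4-line, but it gives zero on $d_k$, $f_k$, $g_k$, and $h_i^2h_j^2$ (see \cite[Example~1.23]{BX}). On the 3-line, Burklund and Xu \cite{BX} proved that $d_4(h_j^3) = h_0^3g_{j-2} \neq 0$ for $j \geq 6$. One cannot expect such formulas in general, because Weinan Lin \cite{WLin} has shown that the differentials on the $h_j^2$ have unbounded length. As in \cite{HHR}, we will prove that differentials exist without finding their targets. \\

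To describe the proof, let $n$ be a large power of 2, let $G = C_{2n}$, and let $A = \Z_2[\zeta]$, where $\zeta$ is a primitive $2n$-th root of unity. Formal $A$-modules in characteristic $\zeta - 1$ form a stack $\cN$, presented by a ring $V = \F[u_1,u_2,\ldots]$ with augmentation ideal $\m$. Let $\cB$ be the quotient of $\cN$ by the involution $\zeta \mapsto \zeta^{-1}$. The automorphism $\zeta$ traces out a circle in the moduli of formal groups. Integration over this circle is the right-hand map in the diagram
$$\begin{tikzcd}[column sep=small]
\Ext^{4,2N}_{\mathcal{A}_*}(\F,\F) & \Ext^{4,2N}_{BP_*BP}(BP_*, BP_*/I_4) \ar[l] \ar[r, "\tau"] & H^3(\cB; V).
\end{tikzcd}$$
Write $\nu(N)$ for the 2-adic valuation of $N$. When $\nu(N)$ is large, a Bockstein argument leaves four kinds of classes that could survive (Proposition~\ref{prop:candidates}). They are $g_k$, the classes $\Sq^1 c_k$, the products $h_i^2h_j^2$, and the classes $\Sq^1(h_ih_jh_k)$. The next two theorems exclude them.

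\begin{thm}[Theorem~\ref{thm:obstruction}, Obstruction Theorem]
For each $n$ there are a generalized Moore spectrum $W$ of type 4 and a constant $C$ with the following property. If $\nu(N)$ is large and $\bar y$ is a permanent cycle of bidegree $(4,2N)$ in the Adams--Novikov spectral sequence of $W$, then $\tau(\bar y) = 0$ in $H^3(\cB; V/u_1^{N-C})$.
\end{thm}

\begin{thm}[Theorem~\ref{thm:detection}, Algebraic Detection Theorem]
If $n$ and $\nu(N)$ are large and $\bar y$ is any lift of a class of one of the four kinds, then $\tau(\bar y) \neq 0$ in $H^3(\cB; V/\m^{2^{\nu(N)}+1})$.
\end{thm}

The plan of playing a detection theorem against a gap theorem comes from \cite{HHR}, which builds on \cite{RavenelArf}. So does the use of formal $A$-modules. Our argument differs from theirs in three ways. First, we use the whole Adams resolution by a localization of $MU^{((G))}$, rather than its first term. This gives access to the higher cohomology of $\cN$. Second, our stems are congruent to $-4$ modulo a large power of 2, which is just outside the gap. We show that the resulting error is divisible by a large power of $v_n$, and this is the source of the ideal $(u_1^{N-C})$. Third, we pass from $G$ to a dihedral group. On $\cN$ the map $\tau$ is a derivation, so it kills $h_i^2h_j^2$. On $\cB$ the circle is not oriented, and squares become visible.

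\subsection{Summary of the contents}
In Section~\ref{sec:CE}, we prove the facts about the Steenrod algebra that we need, using a recursion of Weinan Lin \cite{WLin}. In Section~\ref{sec:AN}, we compare the Adams and Adams--Novikov spectral sequences and reduce to the four kinds of classes. In Section~\ref{sec:slice}, we prove a gap theorem with coefficients in generalized Moore spectra. In Section~\ref{sec:obstruction}, we define $\tau$ and prove the Obstruction Theorem. In Section~\ref{sec:detection}, we prove the Algebraic Detection Theorem and Theorem~\ref{INTROthm:main}. Everything is localized at 2, and $N$ is always a positive integer.

\section{The Cartan--Eilenberg Spectral Sequence}\label{sec:CE}

Write $P = \F[t_1,t_2,\ldots]$ for the dual Steenrod algebra, with $|t_k| = 2^k-1$ and $\Delta t_k = \sum t_i \otimes t_{k-i}^{2^i}$. We call this grading the \emph{weight}. For a comodule $M$, put $H^s(M)_w = \Ext_P^{s,w}(\F,M)$ and $H^s_w = H^s(\F)_w$. These groups are zero when $w$ is not an integer. The \emph{leading digit} of a positive integer is the largest power of 2 not exceeding it. Steenrod operations are those of \cite{May} on the cohomology of cosimplicial commutative $\F$-algebras, so $\Sq^0$ is the Frobenius.

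By \cite{Adams, Wang}, $H^*$ is generated in degrees $s \leq 3$ by $h_i \in H^1_{2^i}$ and $c_i \in H^3_{11 \cdot 2^i}$, subject only to
\begin{equation}\label{eq:Wang}
h_ih_{i+1} = 0, \qquad h_ih_{i+2}^2 = 0, \qquad h_{i+1}^3 = h_i^2h_{i+2}.
\end{equation}
About the 4-line we use only that $H^4_{3\cdot 2^{k+2}} = \F\{g_k\}$ for $k \geq 1$ (\cite{WHLin}, \cite[Lemma~6.6]{LSWX}).

\subsection{The comodules $Q^a$ and $\bQ^a$}

Let $Q = \F[q_0,q_1,\ldots]$, with $|q_k| = 2^k-1$ and coaction $q_k \mapsto \sum q_i \otimes t_{k-i}^{2^i}$. Let $\bQ = Q/q_0$, and write $Q^a$ and $\bQ^a$ for the parts of polynomial degree $a$. If $\Sigma$ is the weight shift and $\Psi$ is the doubling functor, then $\bQ^a \cong \Sigma^a\Psi Q^a$, with $q_{k+1}$ corresponding to $q_k$. Filtering $Q^1$ by weight gives the \emph{cell spectral sequence}
$$\textstyle\bigoplus_k q_k \cdot H^*(M) \Longrightarrow H^*(M \otimes Q^1), \qquad d_1(q_kz) = q_{k-1}h_{k-1}z,$$
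and there is a similar one for each quotient of $Q^1$.

Let $\kappa: Q^a \otimes Q^i \to Q^{a-1} \otimes Q^{i+1}$ be the derivation $\sum_k \partial/\partial q_k \otimes q_k$, and let $Z_a^i$ be its kernel. The complex $(Q \otimes Q, \kappa)$ is the tensor product of $\F[q_k^2]$ with a Koszul complex. It follows that $Z_0^i = Q^i$, that $Z_a^1 \cong Q^{a+1}$ for $a$ even, and that there are exact sequences
\begin{equation}\label{eq:Z}
0 \to Z_a^i \to Q^a \otimes Q^i \to Z_{a-1}^{i+1} \to 0.
\end{equation}

\begin{lem}[Lemma 3.3 in \cite{WLin}]
Let $E = P/(t_1^2,t_2^2,\ldots)$. As comodules over the squares in $P$,
$$\Ext_E^0(\F,Q^a) = \Psi Q^{\lfloor a/2\rfloor}, \qquad \Ext^i_E(\F,Q^a) = \Sigma^{a+i}\Psi Z_a^i \quad (i \geq 1).$$
\end{lem}

We say that a group is \emph{built from} a list of groups if it has a finite filtration whose quotients are subquotients of them. The Cartan--Eilenberg spectral sequence of $P \to E$ shows that
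\begin{align}
H^s(Q^a)_w &\text{ is built from } H^s(Q^{\lfloor a/2\rfloor})_{w/2} \text{ and } H^{s-i}(Z_a^i)_{(w-a-i)/2},\ i \geq 1, \label{eq:CE1}\\
H^s(\bQ^a)_w &\text{ is built from } H^{s-i}(Q^a \otimes Q^i)_{(w-a-i)/2},\ i \geq 0. \label{eq:CE2}
\end{align}
Since $E$ coacts trivially on $\Psi M$, we may tensor the left sides with $\Psi M$ and the right sides with $M$.

\subsection{Vanishing below a highly divisible weight}
Lin iterates (\ref{eq:CE1}) in weights near a power of 2. We need all highly divisible weights, and a range that is linear in $a$.

\begin{prop}\label{prop:vanishing}
For each $s$ there is a constant $K$ with the following property. Suppose that $a,l \geq 0$ and $K(a+l) \leq 2^{\nu(N)}$. Then $H^s(Q^a)_{N-l} = 0$ if $l > 0$, and $H^s(\bQ^a)_{N-l} = 0$ if $a + l > 0$.
\end{prop}

\begin{proof}
We prove the first claim for $Q^a \otimes M$, where $M$ is a tensor product of comodules $Q^{b_j}$ with $\sum b_j \leq b$, and $K$ may depend on $b$. The second claim then follows from (\ref{eq:CE2}). We induct on $s$, and for fixed $s$ on $b$.

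Filter each factor of $M$ by powers of $q_0$. The quotients are $\Sigma^c\Psi M'$, where $M'$ is a tensor product of total degree $c \leq b$. By (\ref{eq:CE1}) and (\ref{eq:Z}), our group is built from the groups
$$H^s(Q^{\lfloor a/2\rfloor} \otimes M')_{(N-l-c)/2}, \qquad H^{s-i-k}(Q^{a-k} \otimes Q^{i+k} \otimes M')_{(N-l-c-a-i)/2},$$
with $i \geq 1$ and $k \geq 0$. Those of the second kind vanish by induction on $s$. On those of the first kind we repeat the process. After $m$ steps, the parameters are $N/2^m$, $\lfloor a/2^m\rfloor$, and some $l_m$ with $0 < l_m \leq l/2^m + b$.

Stop at the least $m$ with $2^m > a+l$. If $b = 0$, the weight is not an integer. If $b > 0$, what remains is a tensor product of total degree at most $b$. We let one of its factors play the role of $Q^a$ and use the induction on $b$. Every appeal to induction required only that $2^{\nu(N)}/(a+l)$ be large in terms of $s$ and $b$.
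\end{proof}

\begin{cor}\label{cor:vanishing}
There is a constant $K$ such that, for $s \leq 5$ and $1 \leq a \leq 2^{\nu(N)}/K$:
\begin{enumerate}
\item $\Sq^0: H^s_N \to H^s_{2N}$ and $q_0^a: H^s_N \to H^s(Q^a)_N$ are isomorphisms;
\item $H^s(Q^a/(q_0,\ldots,q_3))_N = 0$.
\end{enumerate}
\end{cor}

\begin{proof}
For $\Sq^0$, apply (\ref{eq:CE1}) to $Q^0$. For $q_0^a$, filter $Q^a$ by powers of $q_0$. For (2), the exact sequences for multiplication by $q_1$, $q_2$, and $q_3$ carry the vanishing for $\bQ$ to each successive quotient.
\end{proof}

\subsection{Sharp results in low filtration}

\begin{lem}\label{lem:H0}
We have $H^0(Q^a) = \F\{q_0^a\}$. If $i \leq 2$ and $w > a$, then $H^0(Q^a \otimes Q^i)_w = 0$.
\end{lem}

\begin{proof}
Sending $q_k/q_0$ to $t_k$ identifies the degree $a$ part of $q_0^{-1}Q$ with $P$, and $Q^a$ with the polynomials of degree at most $a$. This gives the first claim. The primitives of $P \otimes Q^i$ are the conjugated coactions of elements of $Q^i$. For $i \leq 2$, there is at most one monomial of weight $w$ in $Q^i$. In the corresponding primitive, the coefficient of $q_0^i$ is a product of conjugates of the $t_k$. It therefore contains $t_1^w$, which has degree $w$.
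\end{proof}

The next lemma is a 2-primary form of a Bockstein calculation in \cite{Andrews}.

\begin{lem}\label{lem:H1}
If $H^1(Q^a)_w \neq 0$, then $w - 2^{\nu(w)+1} < a$. In particular, either $w$ is a power of 2 or its leading digit is less than $2a$.
\end{lem}

\begin{proof}
Since $q_0^{-1}Q$ is cofree, a nonzero class is the boundary of a primitive $f/q_0^k \in Q/q_0^\infty$ with $q_0 \nmid f$. The primitives of $\bQ$ are the polynomials in $q_1$. So $f \equiv q_1^w$ modulo $q_0$, and $k = w - a$. Put $r = \nu(w)$. Set $q_i = 0$ for $i \geq 2$ and $t_i = 0$ for $i \geq r+2$, and work in
$$\F[q_0,q_1^{\pm1},t_1,\ldots,t_{r+1}]/(q_1t_i^2 + q_0t_{i+1} : 1 \leq i \leq r+1).$$
This ring is free over $\F[q_0,q_1^{\pm1}]$ on the squarefree monomials in the $t_i$. The coaction of $q_i$ maps to zero in it for $i \geq 2$. Hence $(q_1+q_0t_1)^w \equiv q_1^w$ modulo $q_0^k$. But $t_1^{2^r} = (q_0/q_1)^{2^r-1}t_{r+1}$, so the difference is not divisible by $q_0^{2^{r+1}}$. Therefore $k < 2^{r+1}$. If $w$ is not a power of 2, then $w - 2^{r+1}$ is at least half of its leading digit.
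\end{proof}

Let $\phi: H^s(Q^a)_w \to H^s(Q^{2a})_{2w}$ and $\psi: H^s(Q^a)_w \to H^s(\bQ^a)_{2w+a}$ be the edge maps of (\ref{eq:CE1}) and (\ref{eq:CE2}). Let $\flat: \bQ^a \to \Sigma^aQ^{2a}$ be the comodule map with $q_{k+1} \mapsto q_k^2$. On cochains, $\flat\psi = \phi$ and $\psi\flat = \Sq^0$. Therefore
\begin{equation}\label{eq:frob}
(\Sq^0)^j\psi = \psi\phi^j, \qquad (\Sq^0)^{j+1} = \psi\phi^{j}\flat.
\end{equation}

\begin{lem}\label{lem:frob}
The map $\psi\phi^j$ is injective on $H^s(Q^a)_w$ if $s \leq 2$, or if $s = 3$ and $w > 3a+1$.
\end{lem}

\begin{proof}
In both spectral sequences the row $i = 1$ vanishes by parity. For $s \leq 3$, the only possible differential into the bottom row is then a $d_3$ from $H^0(Z^2_{2a})_{w-a-1}$ or from $H^0(Q^a \otimes Q^2)_{w-1}$. These groups vanish by Lemma~\ref{lem:H0}. The hypothesis is preserved when $a$ and $w$ are doubled.
\end{proof}

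\begin{prop}\label{prop:sources}
Let $B$ be the leading digit of $N$. Let $e$ be a power of 2 dividing $N$, with $B \geq 8e$ and $N - B \geq 3e$. If $\nu(N)$ is large, then $H^s(\bQ^a)_N = 0$ for $s \leq 2$ and $0 < a < e$.
\end{prop}

\begin{proof}
The case $a = 1$ is Proposition~\ref{prop:vanishing}. Since $N \geq 11e$, all the groups $H^0$ in (\ref{eq:CE2}) vanish by Lemma~\ref{lem:H0}. \\

\noindent\textbf{Case 1:} $a$ is even. We must treat $H^1(Q^a)_w$ and $H^2(Q^a)_w$ with $2w = N-a$. The first vanishes by Lemma~\ref{lem:H1}, because $B < 2w < 2B$. For the second, iterate (\ref{eq:CE1}). The stages with integral weight are indexed by the powers $\lambda \geq 2$ of 2 that divide $a$. Let a prime denote division by $\lambda$. At such a stage the comodule is $Q^{2a'}$ and the weight is $N'-a'$. So our group is built from
\begin{equation}\label{eq:pieces}
H^1(Q^{2a'+1})_{(N'-3a'-1)/2} \quad\text{and}\quad H^0(Z^2_{2a'})_{(N'-3a'-2)/2}.
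\end{equation}
Since $a' \leq e'-1$, we have $B' < N'-3a'-1 < 2B'$ and $B'/2 > 2(2a'+1)$. The first group vanishes by Lemma~\ref{lem:H1}, and the second by Lemma~\ref{lem:H0}. \\

\noindent\textbf{Case 2:} $a \geq 3$ is odd. Put $d = a-1$. By (\ref{eq:CE2}) and the cell spectral sequence, we must treat $H^1(Q^a)_w$ with $2w = N - d - 2^{k+1}$. If $2^{k+1} < B$, then $B/2 < 2w < 2B$, so Lemma~\ref{lem:H1} leaves only $2w = B$. But then $2^{k+1} = N-B-d$, which exceeds $e$ and is not divisible by $e$. If $2^{k+1} = B$, then $2^{\nu(w)+1} = 2^{\nu(d)} \leq e-d$. Thus
$$w - 2^{\nu(w)+1} \geq (3e-d)/2 - (e-d) \geq a,$$
and Lemma~\ref{lem:H1} applies again.
\end{proof}

The weights of the classes $h_i^2h_j^2$ are not covered by Proposition~\ref{prop:sources}, and we need a substitute.

\begin{df}
Let $B$ be a power of 2. A comodule $M$ is \emph{$s$-good for $(l,B)$} if multiplication by $[t_1^B]$, as a map $H^{i-1}(M)_l \to H^i(M)_{l+B}$, is bijective for $i \leq s$ and injective for $i = s+1$.
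\end{df}

This says that a mapping cone has no cohomology in degrees $\leq s$, so it is preserved by extensions. For $B \geq 2$ the cocycle $t_1^B$ is a square. Goodness can therefore be checked on the terms of (\ref{eq:CE1}) and (\ref{eq:CE2}), with $B/2$ in place of $B$. A term in row $i$ need only be $(s-i)$-good.

\begin{prop}\label{prop:good}
Let $e \geq 2$ and $B \geq 16e$ be powers of 2. For $0 \leq a < e$, the comodule $\bQ^a$ is 2-good for $(e,B)$.
\end{prop}

\begin{proof}
We begin with two statements about an arbitrary power of two $B_0$.

(a) \emph{For $i \leq 2$, a subcomodule of $Q^b \otimes Q^i$ is 0-good for $(l,B_0)$ if $l + B_0 > b$ and $B_0 > l+b+i$.} There are no primitives of weight $l+B_0$, by Lemma~\ref{lem:H0}. Modulo $t_2,t_3,\ldots$, the coaction is $q_k \mapsto q_k + q_{k-1}t_1^{2^{k-1}}$. So a monomial of weight $l$ can occur in a coaction with coefficient $t_1^r$ only when $r \leq l+b+i$. Hence $z \otimes t_1^{B_0}$ is not a coboundary for any $z \neq 0$ of weight $l$.

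(b) \emph{Let $\mu$ be a power of 2 with $b, |l| < 2\mu$. Then $Q^b$ is 1-good for $(l,B_0)$ if $l + B_0 > 3b+\mu$ and $B_0 > l+b+\mu$.} These inequalities force $B_0 \geq 2\mu$. Iterate (\ref{eq:CE1}). After $m$ steps, where $2^m \leq \mu$, the term in row 1 is $Z^1_{b'}$ with $b' = \lfloor b/2^m\rfloor$. It is 0-good for $((l/2^m-b'-1)/2,\, B_0/2^{m+1})$ by (a). At $2^m = 2\mu$ we reach the comodule $\F$, and $l/2^m$ is zero or not an integer. In either case it is 1-good.

We now prove the proposition. For $a = 0$ it follows from (\ref{eq:Wang}). For $a > 0$ we use (\ref{eq:CE2}), in which the term $Q^a \otimes Q^2$ is 0-good by (a). \\

\noindent\textbf{Case 1:} $a$ is even. As in (\ref{eq:pieces}), we need $Q^{2a'+1}$ to be 1-good for $((e'-3a'-1)/2,\,B'/2)$, and $Z^2_{2a'}$ to be 0-good for $((e'-3a'-2)/2,\,B'/2)$. Here $a' \leq e'-1$ and $B'/2 \geq 8e'$. The first follows from (b) with $\mu = e'$, and the second from (a). \\

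\noindent\textbf{Case 2:} $a$ is odd. We need $Q^a \otimes Q^1$ to be 1-good for $(l,B/2)$, where $l = (e-a-1)/2$. The cells $q_k$ with $2^k \leq e$ give copies of $Q^a$ that are 1-good for $(l-2^k+1,\,B/2)$, by (b) with $\mu = e/2$. The quotient by these cells is zero in weight $l$. It remains to show that its $H^0$ and $H^1$ vanish in weight $l+B/2$.

The cell $q_k$ contributes $H^*(Q^a)_w$ with $w = B/2 - 2^k + l+1$. Since $0 < l+1 \leq e/2$, we have $w \neq 0$, so there is no $H^0$. For $2e \leq 2^k \leq B/4$ there is no $H^1$, by Lemma~\ref{lem:H1}. For $2^k = B/2$, the differential $d_1$ on $H^1(Q^a)_{l+1}$ is multiplication by $[t_1^{B/4}]$. It is injective by (b) with $\mu = e/2$.
\end{proof}

\section{The Adams--Novikov Spectral Sequence}\label{sec:AN}

Write $\Ext^s(X)_w = \Ext^{s,2w}_{BP_*BP}(BP_*,X)$, and let $I = (2,v_1,v_2,\ldots)$ and $I_r = (2,\ldots,v_{r-1})$. Then $\Ext^s(I^a/I^{a+1})_w = H^s(Q^a)_w$. The Thom reduction to the Adams $E_2$-page is reduction modulo $I$ followed by $\Sq^0$ \cite[Section~4.4]{RavenelGreen}. For odd $k$, the automorphism $[k]$ of the universal formal group shows that $k^w-1$ annihilates $\Ext^s(X)_w$.

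In this section $\nu(N)$ is large, and we are given a nonzero permanent cycle in $H^4_{2N}$. By Corollary~\ref{cor:vanishing} it is $\Sq^0x$ for a unique $x \in H^4_N$. No differential enters this bidegree, because the possible sources have weights $2N-1$, $2N-2$, and $2N-3$ (Proposition~\ref{prop:vanishing}). Let $y \in \pi_{2N-4}\mathbb{S}$ be detected by $\Sq^0x$.

\subsection{The four kinds of classes}
Let $\beta$ be the Bockstein on $H^*_N$, given by $\beta\Sq^0 = \Sq^1$. On products of the $h_i$, it is the derivation with $\beta h_i = h_{i-1}^2$.

\begin{prop}\label{prop:candidates}
The class $x$ is one of the following:
\begin{enumerate}
\item $\beta(h_ih_jh_k)$, with $j \geq i+2$ and $k \geq j+2$;
\item $h_{i-1}^2h_{j-1}^2$, with $j \geq i+4$;
\item $\beta(c_i)$;
\item $g_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $a = \nu(N)+3$. We first lift $x$ to $\Ext^4(BP_*/I^a)_N$. For a spectrum $X$, let $X'$ be the cofiber of
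$$\Tot \tau_{\geq 2N+a}(X \wedge H\F^{\wedge\bullet+1}) \to \Tot(X \wedge H\F^{\wedge\bullet+1}).$$
The Adams spectral sequence of $X = BP^{\wedge p}$ collapses and gives the $I$-adic filtration, so $\pi_tX' = \pi_tX/I^{2N+a-t}$. For $X = H\F^{\wedge p}$ we get $X' = \tau_{<2N+a}X$. Consider the spectral sequence of $\Tot\,(BP^{\wedge\bullet+1})'$. In stem $2N-4$, the groups of filtration less than 4 are $\Ext^0(BP_*/I^{a+4})_{N-2}$ and $\Ext^2(BP_*/I^{a+2})_{N-1}$. Both vanish by Proposition~\ref{prop:vanishing}. So $y$ has a representative in $\Ext^4(BP_*/I^a)_N$. The map to $\Tot\,(H\F^{\wedge\bullet+1})'$ shows that this representative reduces to $x$.

By Corollary~\ref{cor:vanishing}, the $I$-adic spectral sequence for $\Ext^s(BP_*/I^a)_N$ has $E_1 = H^s_N[q_0]/q_0^a$ for $s \leq 5$. Its differentials commute with $q_0$. Computing the coboundary of the square of a cochain gives $d_1 = q_0\beta$. The abutment is killed by $3^N-1$, which has valuation $a-1$. Hence $x$ lies in the space $\Omega$ of those $z \in H^4_N$ for which $q_0^{a-1}z$ is a boundary.

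Let $C_r^m \subset H^3_N$ consist of the $z$ for which $d_1,\ldots,d_r$ vanish on $q_0^mz$. Since $C_r^{m-1} \subset C_r^m$, we have
$$\dim\Omega = \sum_{r=1}^{a-1}\left(\dim C_{r-1}^{a-1-r} - \dim C_r^{a-1-r}\right) \leq \dim H^3_N - \dim C^0_{a-1}.$$
Products of the $h_i$ lift to $BP_*/2$, so their Bocksteins lift to $BP_*$. Therefore
$$\beta H^3_N \subset \Omega, \qquad \dim\Omega \leq \dim (H^3_N/\beta H^2_N).$$
By (\ref{eq:Wang}), the last quotient has dimension at most one. It is nonzero only in the weights of $h_ih_jh_k$ as in (1), of $h_ih_{j-1}^2$ with $j \geq i+4$, of $c_i$, and of $h_i^3$. In the first three cases, the Bockstein of the named class is the class listed in the statement. It is nonzero, as Theorem~\ref{thm:detection} shows independently of this proposition, so it spans $\Omega$. In the last case $H^4_N$ is spanned by a member of the family (4).
\end{proof}

\subsection{Representatives on a Moore spectrum}
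The class $y$ might have Adams--Novikov filtration 2. This possibility disappears on a generalized Moore spectrum.

\begin{prop}\label{prop:Moore}
Fix a generalized Moore spectrum $W$ of type 4, with $BP_*W = BP_*/J$. If $\nu(N)$ is large, then the image of $y$ in $\pi_*W$ is represented by a class $\bar y \in \Ext^4(BP_*/J)_N$ that reduces to $x$ modulo $I$.
\end{prop}

\begin{proof}
We claim that $\Ext^2(BP_*)_{N-1} \to \Ext^2(BP_*/J)_{N-1}$ is zero. Choose $k$ and powers of two $r$ and $r'$ such that $2^k, v_1^r, v_2^{r'} \in J$, the element $v_1^r$ is invariant modulo $2^{k+1}$, and $v_2^{r'}$ is invariant modulo $(2^{k+1},v_1^{4r})$. As $N-1$ is odd, every class in the source is the Bockstein of some $z \in \Ext^1(BP_*/2)_{N-1}$. It suffices to show that $z$ becomes a multiple of $v_2^{r'}$ in $\Ext^1(BP_*/(2,v_1^r))$.

The module $v_1^{-1}\Ext^1(BP_*/2)$ has finite rank \cite{MRW}. So for $N$ large, $z$ is the sum of a multiple of $v_1^r$ and the boundary of a primitive in $BP_*/(2,v_1^\infty)$. By \cite[Section~5]{MRW} and \cite{Shimomura}, these primitives have, in positive weights, a basis
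$$x_i^s/v_1^j, \qquad i \geq 0, \quad s > 0 \text{ odd}, \quad 1 \leq j \leq a(i,s).$$
Here $x_i \equiv v_2^{2^i}$ modulo $v_1$. The bound $a(i,s)$ is $3 \cdot 2^{i-1}$ if $i \geq 2$ and $s \geq 3$, and is $2^i$ otherwise. In our weight, $3s2^i - j = N-1$. If $2^{i-1} > r$, then $j \equiv 1$ and $a(i,s) \equiv 0$ modulo $2r$, so the basis element is $v_1^r$ times another one. Otherwise $j \leq 3r$ and $s$ is large, so it is $v_2^{r'}$ times another one. This proves the claim.

The image of $y$ therefore has filtration at least 4. Let $\bar y$ represent it. The Thom reduction of $\bar y$ and the image of $\Sq^0x$ both represent it in the Adams spectral sequence of $W$. Apply Proposition~\ref{prop:vanishing} to each cell of $W$. It shows that no differential enters bidegree $(4,2N)$, and that the bottom cell induces an injection on $E_2^{4,2N}$. Hence $\bar y$ reduces to $x$.
\end{proof}

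\section{The Gap Theorem with Coefficients}\label{sec:slice}

Fix a power of two $n \geq 8$. Let $G = C_{2n}$, with generator $\gamma$, and let $\Xi = MU^{((G))}$. The letters $H$ and $L$ denote nontrivial subgroups of $G$. A tower is \emph{pro-zero} if each term receives the zero map from some later term.

\subsection{The slices of $MU^{((G))}$}
We use the following results from \cite[Sections~4--6]{HHR}.
\begin{enumerate}
\item The underlying homotopy ring $\pi^u_*\Xi$ is polynomial on classes $\gamma^ir_k$ of degree $2k$, where $0 \leq i < n$ and $k \geq 1$, and $\gamma^nr_k = (-1)^kr_k$. In the canonical strict isomorphism from its formal group law to the $\gamma$-conjugate, the coefficient of $x^{2^j}$ is $\pm r_{2^j-1}$ modulo decomposables.
\item The slice associated graded is $\gr\Xi = \HZ \wedge S^0[G\cdot\bar r_1, G\cdot\bar r_2,\ldots]$. It has one summand $\HZ \wedge G_+ \wedge_L S^{m\rho_L}$ for each orbit of monomials up to sign, where $L$ is the stabilizer. Maps between such slices of equal dimension are determined by their effect on $\pi^u_*$.
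\item The $\Xi$-module $\Xi \wedge \Xi$ is a wedge of modules $\Xi \wedge G_+ \wedge_L S^{m\rho_L}$.
\end{enumerate}
The slice filtration of $\Xi$ agrees with the regular slice filtration, which is multiplicative \cite{Ullman}. For $i \leq 3$, the next statement is the Cell Lemma of \cite{HHR}.

\begin{lem}\label{lem:cell}
For $i \geq 1$, the group $\pi^L_{m\rho_L-i}\HZ$ vanishes unless $i \geq 4$ and $1 \leq m \leq i$. For $i = 4$ it is nonzero in two cases:
\begin{enumerate}
\item $L = C_2$ and $m = 2$, when it is $\Z$ and injects into underlying homotopy;
\item $|L| \geq 4$ and $m = 1$, when it is $\Z/2$ and its generator $e_L$ restricts to zero on proper subgroups.
\end{enumerate}
\end{lem}

\begin{proof}
The group is zero for $m \leq 0$. For $m > 0$ it is $\tilde H^{i-m-1}(S(m\bar\rho_L)/L;\Z)$, where $\bar\rho_L$ is the reduced regular representation. This orbit space is connected. It is a point for $L = C_2$ and $m = 1$, and a circle for $L = C_2$ and $m = 2$. In all other cases the sphere is simply connected, so $H^1 = 0$. For $m = 1$ and $|L| \geq 4$, the rational $H^2$ vanishes. The fundamental group is the quotient of $L$ by the isotropy groups \cite{Armstrong}, which is $\Z/2$. Finally, $e_L$ restricts to zero on the subgroup of index 2 because the target is torsion-free.
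\end{proof}

In this section, $v_i$ is the coefficient of $x^{2^i}$ in the 2-series, and $\bar v_i$ is its lift to $\pi^{C_2}_{*\rho_2}MU_\mathbb{R}$. Put
$$\nv_0 = 2, \qquad \nv_i = N_{C_2}^G(\bar v_i)^2 \quad (i \geq 1), \qquad \mathfrak{a}_b = (\nv_0^b,\ldots,\nv_{n-1}^b).$$
In $\pi^u_*\Xi$, the ideal $(\nv_0,\ldots,\nv_{r-1})$ has radical $I_r$.

Let $X \subset \gr\Xi$ and $\Lambda \subset \pi^u_*\Xi$ be the parts generated by the $\gamma^ir_k$ with $k < 2^n$. Let $\Lambda_0$ be the ring of $G$-invariants of $\Lambda$ in degrees divisible by $2|G|$. It is Noetherian, it contains $\nv_0,\ldots,\nv_n$, and $\Lambda$ is finite over it. For $i \geq 1$, it acts on
$$\Pi^H(i) = \textstyle\bigoplus_{l \in \Z}\pi^H_{l\rho_H-i}X.$$
This module is spanned by transfers $\tr_L^H(\mu e)$, where $\mu \in \pi^L_{*\rho_L}X \subset \Lambda$ and $e$ comes from a finite list supplied by Lemma~\ref{lem:cell}. It is therefore finitely generated.

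\begin{lem}\label{lem:torsion}
The $\nv_n$-power torsion in the tower $\Pi^H(4)/\mathfrak{a}_b$ is pro-zero.
\end{lem}

\begin{proof}
By the Artin--Rees lemma, this property of finitely generated $\Lambda_0$-modules passes to submodules and extensions. It holds for $\Lambda$, since $2,v_1,\ldots,v_n$ is a regular sequence. By Lemma~\ref{lem:cell}, the quotient of $\Pi^H(4)$ by its 2-torsion embeds in $\Lambda$.

The 2-torsion is a direct sum of submodules indexed by the $L \subset H$ with $|L| \geq 4$. The summand for $L$ has a basis of classes $\tr_L^H(\mu e_L)$, with $\mu$ running over distinct $H$-orbits of monomials with stabilizer $L$. Let
$$\Lambda_L = \F[\gamma^ir_k : 0 \leq i < |G/L|,\ k < 2^n]$$
be the largest quotient ring of $\Lambda/2$ on which $L$ acts trivially. Restrict to $L$, and then send $\mu e_L$ to the image of $\mu$ in $\Lambda_L$. This embeds the summand in $\Lambda_L$. The embedding is $\Lambda_0$-linear, because a nontrivial $L$-orbit sum of monomials annihilates $e_L$ and vanishes in $\Lambda_L$.

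It remains to treat $\Lambda_L$. Over this ring the formal group law has a strict automorphism $\theta$ with $\theta^{|L|/2} = [-1]$; both are defined through degree $2^n$. Let $p_j$ be the coefficient of $x^{2^j}$ in $\theta(x) -_F x$, and put $m = |G/L|$. Modulo decomposables, $p_j = \sum_{i<m}\gamma^ir_{2^j-1}$. So $p_1,\ldots,p_m$ is a regular sequence. Since $(\theta-1)^{|L|/2}$ is a unit multiple of 2, the height of the formal group at any point is $|L|/2$ times the height of $\theta-1$. Thus $I_n$ and $I_{n+1}$ have the same radicals as $(p_1,\ldots,p_{m-1})$ and $(p_1,\ldots,p_m)$. The property follows.
\end{proof}

\begin{prop}\label{prop:Koszul}
Let $\Xi_b$ be the Koszul module $\Xi/(\nv_0^b,\ldots,\nv_{n-1}^b)$. The towers
$$\textstyle\bigoplus_l\pi^H_{l\rho_H-i}\Xi_b \quad (i = 1,2,3) \qquad\text{and}\qquad \bigoplus_l\pi^H_{l\rho_H-3}(\Xi_b/\nv_n^\infty)$$
are pro-zero.
\end{prop}

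\begin{proof}
Form these modules over the slice filtered ring $\Xi$, placing each $\nv_j$ in the filtration equal to its dimension. There is a finite spectral sequence from the Koszul homology groups
$$H_k\left(\mathfrak{a}_b;\ \textstyle\bigoplus_l\pi^H_{l\rho_H-i-k}\gr\Xi\right), \qquad 0 \leq k \leq n,$$
to $\bigoplus_l\pi^H_{l\rho_H-i}\gr\Xi_b$. Split $\gr\Xi$ according to the monomials in the $\gamma^ir_k$ with $k \geq 2^n$. The coefficient module becomes a direct sum of shifted summands of the finitely many modules $\Pi^L(i+k)$. By the Artin--Rees lemma, the groups with $k > 0$ are pro-zero. The groups with $k = 0$ vanish for $i \leq 3$. For $i = 4$ their $\nv_n$-power torsion is pro-zero, by Lemma~\ref{lem:torsion}. This proves both statements for the associated graded objects.

By Lemma~\ref{lem:cell}, only the filtrations $d$ with $0 < l|H| - d \leq (n+4)|H|$ contribute. So the groups in question have finite filtrations whose length is bounded independently of $l$ and $b$. A sufficiently long composite of maps that vanish on associated gradeds is zero.
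\end{proof}

\subsection{The periodic theory}
Let $R = \Xi[\nv_{5n}^{-1}]$. The 2-series of $MO$ is zero, so $\Phi^{C_2}\bar v_{5n} = 0$. Hence $\Phi^HR \simeq *$ for every nontrivial $H$. It follows that $R$-modules are cofree, and that their equivalences are detected on underlying spectra \cite[Section~10]{HHR}.

\begin{lem}\label{lem:period}
For some power of two $l$, there is a unit in $\pi^G_{l\rho_G-l|G|}R$.
\end{lem}

\begin{proof}
Let $\lambda$ be a faithful character of $G$. Since $R[a_\lambda^{-1}] \simeq *$, the map $R \to F(S(m\lambda)_+,R)$ has an $R$-linear retraction for some $m$. The virtual bundle $\rho_G - |G|$ over the lens space $S(m\lambda)/G$ has 2-power order $l$. A trivialization gives a class in $\pi^G_{l\rho_G-l|G|}F(S(m\lambda)_+,R)$. Its underlying class is $\pm1$, because $\pi^u_*R$ is even. Now apply the retraction.
\end{proof}

Choose a tower $\{W_\alpha\}$ of generalized Moore spectra of type $n$ under $\mathbb{S}$, with $BP_*W_\alpha = BP_*/J_\alpha$, such that the colimit of the duals $DW_\alpha$ is the fiber of $\mathbb{S} \to L^f_{n-1}\mathbb{S}$ \cite[Sections~4 and~7]{HoveyStrickland}. We write $v$ for a $v_n$-self map. By \cite{HopkinsSmith}, on any finite part of the tower we may assume that $v$ commutes with the transition maps and induces a power of $v_n$ on $BP$-homology.

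\begin{thm}\label{thm:gap}
For each $\alpha$ there is an $\alpha'$ such that, for $\nu(N)$ large, the map $W_{\alpha'} \to W_\alpha$ annihilates
\begin{enumerate}
\item $\pi_{2N-i}(R^{\wedge p} \wedge W_{\alpha'})^{hG}$, for $p \geq 1$ and $i = 1,2,3$;
\item the $v$-power torsion in $\pi_{2N-4}(R \wedge W_{\alpha'})^{hG}$.
\end{enumerate}
\end{thm}

\begin{proof}
The $\Xi$-module $R^{\wedge p}$ is a filtered colimit of wedges of modules $\Xi \wedge G_+ \wedge_L S^{m\rho_L}$ with $m \in \Z$. So Proposition~\ref{prop:Koszul} also holds for $R^{\wedge p} \wedge_\Xi \Xi_b$. Lemma~\ref{lem:period} converts the gradings.

We claim that $\{R \wedge W_\alpha\}$ and $\{R \wedge_\Xi \Xi_b\}$ are isomorphic pro-objects of $R$-modules. Let $\Gamma \to R$ and $\Gamma' \to R$ be the colimits of their $R$-linear duals. On underlying spectra, both are the local cohomology of $R$ at $I_n$. Hence $\Gamma \leftarrow \Gamma \wedge_R \Gamma' \to \Gamma'$ are equivalences. The terms of both systems are compact, so the ind-objects are isomorphic, and the claim follows by duality. This proves (1).

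Inverting $v$ on $R \wedge W_\alpha$ has the same effect as inverting $\nv_n$, as one checks on underlying spectra. So the torsion in (2) is the image of $\pi^G_{2N-3}((R \wedge W_{\alpha'})/\nv_n^\infty)$, and (2) follows as well.
\end{proof}

\section{The Obstruction Theorem}\label{sec:obstruction}

\subsection{Formal $A$-modules and the map $\tau$}
Let $A = \Z_2[\zeta]$, with $\zeta^n = -1$, and let $\pi = \zeta-1$. We refer to \cite{RavenelA} and \cite[Appendix~A2]{RavenelGreen} for formal $A$-modules. Modulo $\pi$, the universal $A$-typical formal module $F$ is defined over $V = \F[u_1,u_2,\ldots]$, where $u_i$ has weight $2^i-1$ and $[\pi](x) = \sum^F u_ix^{2^i}$. Strict isomorphisms give a Hopf algebroid $(V,V[t_1,t_2,\ldots])$, with
\begin{equation}\label{eq:etaR}
\sum\nolimits^F t_i\,\eta_R(u_j)^{2^i} = \sum\nolimits^F u_it_j^{2^i}.
\end{equation}
It receives a map from $(BP_*,BP_*BP)$ that preserves the $t_i$. Let $\m = (u_1,u_2,\ldots)$. Since 2 is a unit multiple of $\pi^n$,
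\begin{equation}\label{eq:deep}
I_nV = 0, \qquad v_n \mapsto u_1^{2^n-1}, \qquad IV \subset \m^{2^n-1}.
\end{equation}
By (\ref{eq:etaR}), we have $\m^a/\m^{a+1} = \bQ^a$, with $u_i$ corresponding to $q_i$.

Let $\cN \to \cM$ be the corresponding map of stacks. Their cohomology is graded by weight. The Galois automorphism $\zeta \mapsto \zeta^{-1}$ acts on the Hopf algebroid, fixing $F$ and the $t_i$. It acts trivially on $\m/\m^2$, because $[\zeta](x)$ and its inverse are both congruent to $x + \sum u_ix^{2^i}$ modulo $\m^2$. Let $\cB = \cN/C_2$ be the quotient stack. Then
\begin{equation}\label{eq:grB}
H^*(\cB;\m^a/\m^{a+1}) = \F[\omega] \otimes H^*(\bQ^a),
\end{equation}
where $\omega$ generates $H^1(C_2;\F)$.

Let the infinite dihedral group $\Z \rtimes C_2$ act on $\cN$ through $C_2$, and let $\cE$ be the quotient. The fiber of $\cE \to \cB$ is $B\Z$. Sending the generator of $\Z$ to the automorphism $[\zeta]$ defines a map $\cE \to \cM$. Let $\chi \in H^1(\Z \rtimes C_2;\F)$ be the character that is nontrivial on $\Z$ and trivial on $C_2$. Then $\chi^2 = \omega\chi$, and $H^*(\cE;V)$ is free over $H^*(\cB;V)$ on 1 and $\chi$.

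\begin{df}
Let $J \subset I_n$ be an invariant ideal. The map
$$\tau: \Ext^s(BP_*/J)_N \to H^{s-1}(\cB;V)_N$$
sends a class to the coefficient of $\chi$ in its pullback to $\cE$. Equivalently, it is pullback followed by integration along $B\Z$. We write $\tau_0$ for $\tau$ followed by restriction to $\cN$.
\end{df}

\subsection{Descent along $R$}

\begin{thm}[Obstruction Theorem]\label{thm:obstruction}
There are a generalized Moore spectrum $W$ of type 4 and a constant $C$, depending only on $n$, with the following property. If $\nu(N)$ is large and $\bar y \in \Ext^4(BP_*W)_N$ represents a class $y \in \pi_{2N-4}W$, then $\tau(\bar y) = 0$ in $H^3(\cB;V/u_1^{N-C})$.
\end{thm}

We will use the following observation twice. Let $M$ be a graded $\Z[v]$-module, and let $M' \subset M[v^{-1}]$ be a $\Z[v^{\pm1}]$-submodule that is finite in each degree. Then there is a finite set of elements $z \in M$ such that every element of $M$ of large degree with image in $M'$ has the form
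\begin{equation}\label{eq:finite}
v^iz + (\text{$v$-power torsion}).
\end{equation}

\begin{proof}
Let $D = G \rtimes C_2$ be the dihedral group, and let $\tilde R$ be the Borel $D$-equivariant ring coinduced from $R$. Inversion on $G$ fixes the subgroup of order 2, so $\tilde R \simeq R \times R$ as a $G$-spectrum. Put
$$Y_\alpha = \Tot_3\,(\tilde R^{\wedge\bullet+1} \wedge W_\alpha)^{hD}.$$
The term of cosimplicial degree $p$ is a finite product of copies of $(R^{\wedge p+1} \wedge W_\alpha)^{hG}$.

Choose $\alpha_0 < \alpha_1$ so that the power of 2 in $J_{\alpha_1}$ exceeds the one in $J_{\alpha_0}$. Choose $\alpha_2$ by applying Theorem~\ref{thm:gap} four times, starting from $\alpha_1$. Let $W$ be the type 4 stage in the construction of $W_{\alpha_2}$. We keep the names $y$ and $\bar y$ for their images. None of the finite sets below depends on $N$ or $y$. \\

\noindent\textbf{Step 1:} \emph{In $\pi_*Y_{\alpha_1}$ we have $y = v^iz$, with $z$ in a finite set.} The spectrum $Y_{\alpha_2}[v^{-1}]$ is $E(5n)$-local. So the map to it from $W_{\alpha_2}[v^{-1}]$ factors through $L_{K(n)}W_{\alpha_2}$, whose homotopy groups are finite \cite[Section~8]{HoveyStrickland}. Hence $y$ has the form (\ref{eq:finite}) in $\pi_*Y_{\alpha_2}$.

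The four layers of $\Tot_3$ contribute to $\pi_{2N-4}$ through $\pi_{2N-4+p}$ of the terms of cosimplicial degree $p = 0,1,2,3$. By Theorem~\ref{thm:gap}(2), the torsion term vanishes in layer 0 after the first transition. By Theorem~\ref{thm:gap}(1), each further transition pushes it past one more layer. So it is zero in $Y_{\alpha_1}$. \\

\noindent\textbf{Step 2:} \emph{Passage to the $E_2$-page.} The spectra $\tilde R^{\wedge p+1} \wedge W_\alpha$ have even homotopy groups $\pi_*\tilde R^{\wedge p+1}/J_\alpha$. Their Postnikov filtrations give a $v$-linear spectral sequence
$$\cH^s_w(\alpha) = H^s\left(\Tot_3C^*(D;\pi_{2w}\tilde R^{\wedge\bullet+1}/J_\alpha)\right) \Longrightarrow \pi_{2w-s}Y_\alpha.$$
The functorial filtration $\Tot\tau_{\geq 2w}(- \wedge MU^{\wedge\bullet+1})$ gives the Adams--Novikov spectral sequence on $W_\alpha$, and the Postnikov filtration on even $MU$-modules. So there is a map from the Adams--Novikov spectral sequence to this one. On $E_2$-pages, it is pullback to the truncated \v{C}ech nerve of the flat map
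\begin{equation}\label{eq:cover}
(\Spec\pi^u_*R)/G = (\Spec\pi_*\tilde R)/D \longrightarrow \cM \times BD.
\end{equation}

The class $y = v^iz$ has filtration at least 4. Replace each relevant $z$ by its first $v$-power multiple of filtration at least 4, and choose a representative $\bar z \in \cH^4$ for it. Then
$$\bar y = v^i\bar z + d_3(b), \qquad b \in \cH^1_{N-1}(\alpha_1).$$

\noindent\textbf{Step 3:} \emph{In $\cH^4(\alpha_0)$, the class $\bar y$ is divisible by a power of $v_n$ of weight at least $N-C$.} Truncation does not affect $\cH^1$. By flat descent, $\cH^1(\alpha_1)[v^{-1}]$ is the first cohomology of $\cM \times BD$ with coefficients in $v_n^{-1}BP_*/J_{\alpha_1}$. It is finite in each weight, by Morava's change of rings theorem \cite[Chapter~6]{RavenelGreen}. So $b$ has the form (\ref{eq:finite}).

The torsion term is the boundary of a $D$-invariant element of $\pi_*\tilde R/(J_{\alpha_1},v_n^\infty)$ of odd weight $N-1$. In odd weights $\gamma^n$ acts by $-1$, so this element is killed by 2. Let $2^k$ be the power of 2 in $J_{\alpha_1}$. The module is flat over $\Z/2^k$, so the element is divisible by $2^{k-1}$. It therefore vanishes modulo $J_{\alpha_0}$. Since $d_3$ commutes with $v$, the claim follows. \\

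\noindent\textbf{Step 4:} \emph{Restriction to formal modules.} Let $\Delta \in V$ be the coefficient of $x^{2^{5n}}$ in $[2](x)$, and put $U = \Spec V[\Delta^{-1}]$. The ring $\pi^u_*\Xi$ is universal for formal group laws with a $G$-action that extends conjugation \cite[Section~11]{HHR}. Since $[\zeta]^n = [-1]$, we obtain a commutative square
$$\begin{tikzcd}
U \times B\Z \ar[r] \ar[d] & (\Spec\pi^u_*R)/G \ar[d] \\
\cE \ar[r] & \cM \times BD.
\end{tikzcd}$$
The right side is (\ref{eq:cover}), and the left side is the base change of $U \to \cB$. Let $\check C$ be the \v{C}ech complex of $U \to \cB$ with coefficients in $V/u_1^{N-C}$. Passing to \v{C}ech nerves and integrating along $B\Z$ gives a $v_n$-power linear map
$$\cH^4(\alpha_0) \to H^3(\Tot_3\check C),$$
which takes $\bar y$ to the image of $\tau(\bar y)$. This image is zero, by Step 3 and (\ref{eq:deep}). The group $H^3(\check C)$ injects into $H^3(\Tot_3\check C)$, so $\tau(\bar y)$ vanishes in $H^3(\check C)$.

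The flat map $U \to \cB$ meets exactly the $A$-heights $1,\ldots,5$. Over an algebraically closed field, formal $A$-modules are classified by their height \cite[Section~1]{Drinfeld}. Hence $\check C$ computes the cohomology of the complement of the locus $u_1 = \cdots = u_5 = 0$. The local cohomology of $V/u_1^{N-C}$ along this locus is concentrated in degree 4. So $H^3(\cB;V/u_1^{N-C}) \to H^3(\check C)$ is injective, and the theorem follows.
\end{proof}

\section{Detection Theorem}\label{sec:detection}

\subsection{The Algebraic Detection Theorem}
From now on, $n \geq 8$ is a fixed power of 2 with $2^n-1 \geq K$, where $K$ is the constant of Corollary~\ref{cor:vanishing}.

\begin{thm}[Algebraic Detection Theorem]\label{thm:detection}
Suppose that $\nu(N)$ is large, and that $\bar y \in \Ext^4(BP_*/I_4)_N$ reduces modulo $I$ to one of the classes listed in Proposition~\ref{prop:candidates}. Then $\tau(\bar y) \neq 0$ in $H^3(\cB;V/\m^{2^{\nu(N)}+1})$.
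\end{thm}

We first note that this value of $\tau(\bar y)$ depends only on the reduction of $\bar y$. By Corollary~\ref{cor:vanishing}(2), a class that reduces to zero comes from $(I^a+I_4)/I_4$ for some $a > 2^{\nu(N)}/K$. By (\ref{eq:deep}), this ideal maps into $\m^{2^{\nu(N)}+1}$. In particular, the theorem implies that the listed classes are nonzero.

Let $P_r = \F[t_1,\ldots,t_r]$. There is a map of Hopf algebroids from $(\F,P_4)$ to $(BP_*/I_4,BP_*BP/I_4)$. We will use the lifts that come from $P_4$, and we keep the same names for them. The function $t_1$ is additive and takes the value $u_1$ on $[\zeta]$. Together with the Cartan formula, this gives
\begin{equation}\label{eq:tau}
h_i|_{\cE} = h_i + u_1^{2^i}\chi, \qquad \tau\Sq^0 = \Sq^0\tau, \qquad \tau\Sq^1 = \Sq^1\tau + \omega\,\Sq^0\tau.
\end{equation}

If a class in $H^3(\cB;V)_N$ lifts to $\m^e$, we call the image of a lift in (\ref{eq:grB}) a \emph{leading term of order $e$}. The class is nonzero modulo $\m^{e+1}$ unless its leading term lies in the image of
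\begin{equation}\label{eq:delta}
\delta: H^2(\cB;V/\m^e)_N \to H^3(\cB;\m^e/\m^{e+1})_N.
\end{equation}
The same holds for $\cN$. Consider the three cases
\begin{equation}\label{eq:cases}
(N,e) = (2^i+2^j+2^k,\ 2^i), \qquad (11\cdot2^i,\ 2^i), \qquad (24 \cdot 2^i,\ 2^{i+1}),
\end{equation}
where $j \geq i+2$ and $k \geq j+2$. In each of them the source of $\delta$ is zero, for both $\cB$ and $\cN$, by Proposition~\ref{prop:sources} and (\ref{eq:Wang}). We now go through the four kinds of classes.

\subsection{The decomposable classes}

\begin{lem}\label{lem:products}
Let $e = 2^i$. In $H^2(\bQ^e)$, we have $u_1^eh_jh_k \neq 0$ for $j \geq i+2$ and $k \geq j+2$, and $u_1^eh_{j-1}^2 \neq 0$ for $j \geq i+4$.
\end{lem}

\begin{proof}
By (\ref{eq:frob}) and Lemma~\ref{lem:frob}, it is enough to show that $q_0h_ah_b \neq 0$ in $H^2(Q^1)$ when $1 \leq a \leq b-2$ or $2 \leq a = b$. In the cell spectral sequence, a differential hitting it has source $q_mh_r$, with $m \geq 1$ and $2^m-1+2^r = 2^a+2^b$. This forces $r = 0$, $a = b$, and $m = a+1$. But $d_1(q_{a+1}h_0) = q_ah_ah_0 \neq 0$.
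\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detection} for the classes (1) and (2)]
Let $e = 2^i$. By (\ref{eq:tau}), the class $\tau(\beta(h_ih_jh_k))$ has the leading term
$$u_1^e\left(\omega\,h_jh_k + \beta(h_jh_k)\right).$$
It is nonzero by Lemma~\ref{lem:products}, and we are in the first case of (\ref{eq:cases}).

The class $\tau(h_{i-1}^2h_{j-1}^2)$ has the nonzero leading term $\omega\,u_1^eh_{j-1}^2$. By Proposition~\ref{prop:good} and (\ref{eq:grB}), the source of (\ref{eq:delta}) is $h_j \cdot H^1(\cB;V/\m^e)_e$. So the image of $\delta$ lies in
$$h_j \cdot H^2(\cB;\m^e/\m^{e+1})_e = \F\{\omega^2u_1^eh_j\},$$
which does not contain the leading term.
\end{proof}

\subsection{The classes $\beta(c_i)$}

\begin{proof}[Proof of Theorem~\ref{thm:detection} for the classes (3)]
Since $h_2^2h_0 = 0$, there is a cochain $\xi$ of weight 9 with $d\xi = [t_1^4|t_1^4|t_1]$. Then $c = \xi \cdot [t_1^2] + [t_1^4|t_1^4|t_2]$ is a cocycle of weight 11. On cochains, $\tau_0$ is the shuffle map, which inserts $[\zeta]$ in each slot in turn. It commutes with $d$ and satisfies the Leibniz rule. Modulo $\m^2$ we therefore have
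$$\tau_0(c) = \tau_0(\xi) \cdot [t_1^2] + [t_1^4|t_1^4] \cdot u_2, \qquad d\tau_0(\xi) = [t_1^4|t_1^4] \cdot u_1.$$
As $h_2^2 \neq 0$, the second equation shows that $\tau_0(\xi)$ represents a nonzero class in $H^1(\bQ^1/u_1)_9$. The only possibility in the cell spectral sequence is $u_3h_1$. So the coefficient of the top cell $u_3$ in $\tau_0(c)$ is $h_1^2 \neq 0$. Thus $c$ represents $c_0$, and $\tau_0(c)$ has a nonzero leading term $z \in H^2(\bQ^1)_{11}$.

By (\ref{eq:CE2}) and Lemmas~\ref{lem:H0} and~\ref{lem:H1}, the class $z$ is in the image of $\psi$, and $H^s(\bQ^1)_{11} = 0$ for $s \leq 1$. The first fact gives $(\Sq^0)^iz \neq 0$ for all $i$, by Lemma~\ref{lem:frob}. The second shows that $z$ is also the leading term of $\tau(c)$. Now $\beta(c_i) = (\Sq^0)^{i-1}\Sq^1c_0$. By (\ref{eq:tau}), its image under $\tau$ has the leading term
$$(\Sq^0)^{i-1}\Sq^1z + \omega\,(\Sq^0)^iz \neq 0$$
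of order $2^i$. We are in the second case of (\ref{eq:cases}).
\end{proof}

\subsection{The $\bar\kappa$-family}

\begin{lem}\label{lem:g}
There is a class $g \in \Ext_{P_2}^{4,24}(\F,\F)$ with $\tau_0(g) = u_2^2h_0^2h_4$ in $H^3(\cN;V/u_1)$.
\end{lem}

\begin{proof}
Write $H^*(P_r)$ for the cohomology of $P_r$, so that $H^*(P_1) = \F[h_0,h_1,\ldots]$. Let $H^*(P_1,P_2)$ be the cohomology of the fiber of the map of cobar complexes. It is a module over $H^*(P_1)$, and it has Steenrod operations that commute with the connecting map $\partial$. The equation $dt_2 = [t_1|t_1^2]$ defines a class $\epsilon \in H^2(P_1,P_2)$ that maps to $h_0h_1$. Put $\rho = h_1\Sq^1\epsilon + h_0h_2\epsilon$. In $H^*(P_1)$ we find
$$\Sq^1\epsilon \mapsto h_0^2h_2 + h_1^3, \qquad \rho \mapsto h_1^4, \qquad \Sq^0\Sq^2\Sq^1\epsilon \mapsto h_1^4h_4 + h_2^4h_3.$$
So there is a class $g \in H^4(P_2)$ with
$$\partial g = \Sq^0\Sq^2\Sq^1\epsilon + h_4\rho + h_3\Sq^0\rho.$$

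Modulo $u_1$, the image of $[\zeta]$ in the group $\Gamma_2 = \Spec P_2$ is the central element $(t_1,t_2) = (0,u_2)$, and its image in $\Gamma_1 = \Spec P_1$ is trivial. Over $\F[u_2]$, it therefore defines a commutative square
$$\begin{tikzcd}
\Z \times \Gamma_2 \ar[r] \ar[d] & \Gamma_2 \ar[d] \\
\Gamma_2 \ar[r] & \Gamma_1.
\end{tikzcd}$$
The relative cohomology of the left side is $\partial\chi \cdot H^*(P_2)[u_2]$. We obtain an $H^*(P_1)$-linear map $\tau': H^s(P_1,P_2) \to H^{s-2}(P_2)[u_2]$ with $\tau'\partial = \tau_0$. It commutes with Steenrod operations, since $\chi^2 = 0$ in $H^*(\Z)$. Now $\tau'(\epsilon) = u_2$ has cohomological degree zero, so $\tau'(\Sq^1\epsilon) = 0$. Therefore
$$\tau_0(g) = u_2h_0h_2h_4 + u_2^2h_1h_3^2.$$
The relation $h_1h_3^2 = 0$ has weight 18, so it already holds over $P_4$. By (\ref{eq:etaR}), we have $\eta_R(u_3) \equiv u_3 + u_2t_1^4 + u_2^2t_1$ modulo $u_1$. Hence $u_2h_2 = u_2^2h_0$, and the lemma follows.
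\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detection} for the classes (4)]
Consider the cell spectral sequence of $\bQ^1$ in weight 24. By (\ref{eq:Wang}), it has exactly four classes in degrees 2 and 3, and they cancel:
$$d_1(u_3h_0h_4) = u_2h_0h_2h_4, \qquad d_1(u_4h_0h_3) = u_3h_0h_3^2.$$
The same is true for $\bQ^1/u_1$. Since $\tau_0(g)$ vanishes modulo $\m$ and $H^3(\bQ^1)_{24} = 0$, it has a leading term $z \in H^3(\bQ^2)_{24}$. Since $H^2_{24}$ and $H^2(\bQ^1/u_1)_{24}$ vanish, Lemma~\ref{lem:g} shows that $z$ reduces to $u_2^2h_0^2h_4$ modulo $u_1$.

It follows that $\flat z \in H^3(Q^4)_{22}$ reduces to $q_1^4h_0^2h_4 \in H^3(\bQ^4)_{22}$. In the spectral sequence (\ref{eq:CE2}), this product is represented in row 2 by
$$(q_0^4 \otimes q_0^2)\,h_3 \in H^1(Q^4 \otimes Q^2)_8.$$
This class is nonzero, by statement (a) in the proof of Proposition~\ref{prop:good} with $l = 0$ and $B_0 = 8$. No differential can hit a class in column 1. Thus $\flat z \neq 0$.

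Since $22 > 3 \cdot 4+1$, Lemma~\ref{lem:frob} and (\ref{eq:frob}) give $(\Sq^0)^iz \neq 0$ for all $i$. This is a leading term of order $2^{i+1}$ for $\tau_0((\Sq^0)^ig)$, and we are in the third case of (\ref{eq:cases}). So $\tau((\Sq^0)^ig)$ is nonzero modulo $\m^{2^{\nu(N)}+1}$ for large $i$. In particular, $(\Sq^0)^ig$ has nonzero image in $H^4_N = \F\{g_{i+1}\}$, and is therefore a lift of $g_{i+1}$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}[New Doomsday Conjecture on the 4-line]\label{thm:main}
There is an integer $j_0$ such that $\Ext^{4,t}_{\mathcal{A}_*}(\F,\F)$ contains no nonzero permanent cycle when $2^{j_0}$ divides $t$.
\end{thm}

\begin{proof}
Let $n$ be as in this section, and take $W$ and $C$ from Theorem~\ref{thm:obstruction}. Every lower bound that we have imposed on $\nu(N)$ depends only on these choices. Let $t = 2N$, with $\nu(N)$ above all of these bounds and $2^{\nu(N)} > C$.

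Suppose that $\Sq^0x$ is a nonzero permanent cycle in bidegree $(4,t)$. By Proposition~\ref{prop:candidates}, the class $x$ is of one of the four kinds. In particular $N \geq 3 \cdot 2^{\nu(N)}$, so $u_1^{N-C} \in \m^{2^{\nu(N)}+1}$. By Proposition~\ref{prop:Moore}, the class $x$ lifts to a class $\bar y \in \Ext^4(BP_*W)_N$ that represents an element of $\pi_*W$. The image of $\tau(\bar y)$ in $H^3(\cB;V/\m^{2^{\nu(N)}+1})$ is zero by Theorem~\ref{thm:obstruction} and nonzero by Theorem~\ref{thm:detection}. This is a contradiction.
\end{proof}

Since $g_k$ has internal degree $3 \cdot 2^{k+2}$, Corollary~\ref{INTROcor:kappa} follows.

\end{document}
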